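# Simply connected asymmetric manifolds exist exactly in dimensions at least seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raymond and Schultz asked whether there is a closed simply connected manifold on which no nontrivial finite group acts effectively. We construct smooth examples in every dimension n ≥ 7. No closed manifold homotopy equivalent to one of them has a nontrivial periodic homeomorphism. The bound is sharp: we prove that every closed simply connected topological 6-manifold has an involution.

## 1. Introduction

Call a closed connected manifold *asymmetric* if it has no homeomorphism of finite order other than the identity. Raymond and Schultz [BH1, p. 260] asked:

> Does there exist a closed simply connected manifold on which no finite group acts effectively? (A weaker question, no involution?)

Puppe approached this question through equivariant cohomology; see his survey [Pu2]. The correspondence between involutions and codes studied by Kreck and Puppe [KP] belongs to the same programme.

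**Previous results.** Asymmetric manifolds with nontrivial fundamental group go back to Conner, Raymond and Weinberger [CRW]. Puppe [Pu1] found simply connected 6-manifolds with no nontrivial *orientation-preserving* finite group action. Kreck [Kr2] announced that some of them have no smooth action at all, but Olbermann [Ol] showed that they all have smooth involutions. Kreck's corrected result concerns non-smoothable 6-manifolds and excludes only actions with equivariant tubular neighbourhoods. The problem is recorded as open in [BK, §2] and [Mu, §8].

We prove the following.

**Theorem A.** *For every n ≥ 7 there are infinitely many homotopy types of closed simply connected smooth n-manifolds M such that every closed topological manifold homotopy equivalent to M is asymmetric. These manifolds can be chosen stably parallelizable, or in any prescribed spin bordism class.*

**Theorem B.** *Every closed simply connected topological manifold of dimension 5 or 6 has an orientation-reversing involution. If the manifold is smooth, the involution can be chosen smooth.*

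In dimension 6, Theorem B extends Olbermann's result on a class of smooth spin manifolds with torsion-free homology. Closed simply connected manifolds of dimension 2 or 3 are spheres, and those of dimension 4 have nontrivial periodic homeomorphisms by Edmonds [Ed]. We obtain:

**Corollary.** *A closed simply connected asymmetric manifold of dimension n > 0 exists if and only if n ≥ 7.*

We do not address whether a simply connected smooth 4-manifold can lack periodic *diffeomorphisms*.

**Method.** As in Puppe's work, an action that is trivial on H² deforms the relations in the cohomology ring. We use explicit quadratic relations that resist deformation at every prime, modelled on the algebras of Iarrobino and Emsalem [IE]. The obstacle to this approach has been the involution acting by −1 on H². We remove it by prescribing characteristic numbers of different parity in the degree-two classes, using Massey products and, in dimension 7, torsion linking forms. As in [KP], the manifolds come from bordism and surgery. The final passage to the orbit space is in the spirit of [BH2].

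**Conventions.** Cohomology is integral unless stated otherwise. On compact spaces that need not be manifolds we use Čech cohomology. We write ⟨u⟩ for the value of a top-degree class u on the fundamental class.

## 2. A rigid system of quadratic relations

Fix n ≥ 7 and an integer r that is large compared with n. Let Γ be the path 1–2–⋯–r with two additional edges {2,4} and {2,5}. This graph has no nontrivial automorphism. A set of vertices is *independent* if it contains no edge. Since r is large, we can always choose up to n further vertices that are not adjacent to each other or to any 2n given vertices.

For each vertex i let V_i be free abelian with basis x_{i1}, x_{i2}, x_{i3}. Put V = ⊕V_i, and let SᵈV be the group of polynomials of degree d in these variables. For z ∈ S²V and i ≠ j, let z_{ij} be its component in V_iV_j = V_i ⊗ V_j.

For an edge {i,j} ≠ {2,5} put q_{ij} = Σ_a x_{ia}x_{ja}. Put q_{25} = Σ J_{ab}x_{2a}x_{5b}, where J is the unipotent 3×3 Jordan block. For non-edges put q_{ij} = 0. Thus for every edge, taken in either order, we can write

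q_{ij} = Σ_a x_{ia}y_a, with y₁, y₂, y₃ a basis of V_j.  (1)

Let I ⊂ S²V be generated by all S²V_i and all q_{ij}. It is a direct summand.

**Lemma 1.** *An automorphism g of V preserving I acts on each V_i by a sign ε_i.*

*Proof.* Let x = Σx_i with x² ∈ I. Each 2x_i ⊗ x_j with i ≠ j is then a multiple of q_{ij}, so it is zero by rank. Hence {x : x² ∈ I} = ⋃V_i, and g permutes the V_i. This permutation preserves the edges of Γ, so it is trivial.

Let g_i be the matrix of g on V_i. Along every edge other than {2,5} we have g_i g_jᵀ = ±1. The triangle 2,3,4 shows that h = g₂ is orthogonal, and then g_i = ±h for all i. The edge {2,5} gives hJh⁻¹ = ±J, and the trace forces the sign +. So h is a polynomial in J. It is therefore triangular with constant diagonal, and being orthogonal it is ±1. ∎

**Lemma 2.** *For i ≠ j there is a set of at most nine pairs of surjections λ: V_i → ℤ, λ′: V_j → ℤ with (λ⊗λ′)(q_{ij}) = 0 and the following property. For every prime p, the common kernel of the maps λ⊗λ′ on (V_i⊗V_j)/p is spanned by q_{ij}.*

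We call these the *test pairs* for (i,j).

*Proof.* For a non-edge, take all pairs of coordinate functions. For an edge, let λ_a and λ′_a be the coordinates for the bases in (1). Take (λ_a, λ′_b) for a ≠ b, and (λ₁+λ_a, λ′₁−λ′_a) for a = 2,3. ∎

A *syzygy* is an element Σξ_s ⊗ q_s of V ⊗ I with Σξ_s q_s = 0 in S³V. For x, x′, x″ ∈ V_i and an edge written as in (1), we have the syzygies

x ⊗ x′x″ − x′ ⊗ xx″,  (2)

x ⊗ q_{ij} − Σ_a y_a ⊗ xx_{ia}.  (3)

**Lemma 3.** *Fix a prime p, a vertex i and a homomorphism φ: I → V/p. Suppose that, for every syzygy and every j ≠ i, the component (Σξ_s φ(q_s))_{ij} is a multiple of q_{ij}. Then there is a homomorphism v: V_i → 𝔽_p such that*

φ(xx′) = v(x)x′ + v(x′)x  *for all x, x′ ∈ V_i.*

*Proof.* Work modulo p. Write x_a = x_{ia}, and let φ_j be the V_j-component of φ.

For j ≠ i, syzygy (2) shows that x ⊗ φ_j(x′x″) − x′ ⊗ φ_j(xx″) is a multiple of q_{ij}. It has rank at most two, so it vanishes. Taking x and x′ to be distinct basis elements gives φ(S²V_i) ⊂ V_i/p.

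Now choose a neighbour j of i. By (3), there is a linear function ℓ with

x ⊗ φ_j(q_{ij}) − Σ_a φ(xx_a) ⊗ y_a = ℓ(x)q_{ij}.

Define v by φ_j(q_{ij}) = Σv(x_a)y_a. Comparing coefficients of y_a gives φ(xx_a) = v(x_a)x − ℓ(x)x_a. The identity φ(x_bx_a) = φ(x_ax_b) for a ≠ b then gives ℓ = −v. ∎

A *V-structure* on a space X is a homomorphism V → H²(X) under which I vanishes in H⁴(X). Its *support* is the set of i for which V_i has nonzero image.

Let B be the homotopy fibre of the map K(V*,2) → K(I*,4) given by I ⊂ S²V. Every V-structure on a CW complex comes from a map to B. The Serre spectral sequence gives

H²(B) = V, H³(B) = 0, H⁴(B) = S²V/I.

In particular H₃(B) = 0.

## 3. Two secondary classes

### A class of degree seven

Let X be a compact Hausdorff space, and let x, y ∈ H²(X) satisfy x² = xy = y² = 0. Represent (x,y) by a map X → K = ℂP^∞ × ℂP^∞, and make this map an inclusion using its mapping cylinder. Choose lifts a, b, c ∈ H⁴(K,X) of the universal classes x², xy, y². The class ac − b² maps to zero in H⁸(K), and H⁷(K) = 0. So there is a unique class

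m(x,y) ∈ H⁷(X) with δm(x,y) = ac − b².

The product of a relative class with a class in the image of δ is zero. Hence m does not depend on the lifts. It is natural in X, and m(−x,−y) = m(x,y). This is an integral form of a value of the Bianchi–Massey tensor [CN].

For a space with a V-structure put m_i = m(x_{i1},x_{i2}).

**Lemma 4.** *There is a closed framed 7-manifold Y with such classes x, y and ⟨m(x,y)⟩ = 1.*

*Proof.* Let x, y be the standard generators of H²(S²×S²). Let Y be the principal SU(2)-bundle over S²×S² with Euler class xy. It is stably parallelizable. Let D be the associated disc bundle and U its Thom class.

The map H⁴(D,Y) → H⁴(D) is injective and sends U to xy. So a, b, c pull back to 0, U, 0 in H⁴(D,Y). Therefore δm = −U² = −xyU, which generates H⁸(D,Y). Thus m generates H⁷(Y), and we orient Y accordingly. ∎

### A class of degree eight

Let B₁ be the homotopy fibre of the map K(ℤ³,2) → K(ℤ⁶,4) given by all products x_ax_b, for 1 ≤ a ≤ b ≤ 3. Its minimal model has generators x_a of degree two and y_{ab} of degree three, with dy_{ab} = x_ax_b. The element

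κ = x₁y₁₂y₁₃ − x₂y₁₁y₁₃ + x₃y₁₁y₁₂

is a cocycle. It is not a coboundary, because the differential of any element of degree seven is a polynomial in the x_a alone. So it defines a nonzero class κ ∈ H⁸(B₁;ℚ). Related classes are studied in [NN].

There is a self-map σ of B₁ with σ*x_a = −x_a. On the minimal model it must fix every y_{ab}, so σ*κ = −κ.

Choose a map B → B₁ pulling x_a back to x_{ia}, and let κ_i ∈ H⁸(B;ℚ) be the pullback of κ. If H³(X) = 0, a map X → B₁ is determined up to homotopy by the images of the x_a. On such a space, κ_i therefore depends only on the homomorphism V_i → H²(X). It changes sign when this homomorphism does.

By naturality, m_i vanishes whenever the classes in V_i are all pulled back along a single map to S². The same holds for κ_i on spaces with H³ = 0.

## 4. Construction of the manifolds

**Lemma 5.** *Let E be a simply connected complex of finite type with H₃(E) free, and let n ≥ 7. Every n-dimensional framed or spin bordism class over E has a representative M → E, with M simply connected, that induces isomorphisms on H₂ and H³. If n ≥ 8, we may also require H⁴(E) → H⁴(M) to be injective.*

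*Proof.* Surgery below the middle dimension makes the map ⌊n/2⌋-connected [Kr1]. This suffices for n ≥ 8.

For n = 7, the map H₃(M) → H₃(E) is split surjective. If its kernel is infinite, choose an element a of the kernel that generates an infinite cyclic summand of H₃(M). It comes from H₄(E,M) = π₄(E,M), so we can do surgery on it within the bordism class. Since a is primitive, this replaces H₃(M) by H₃(M)/ℤa [KM, §5]. The map remains 3-connected. After finitely many steps the kernel is finite, and universal coefficients give the isomorphism on H³. ∎

We will apply Lemma 5 to a disjoint union of framed manifolds over E, called *blocks*. Any number ⟨u⟩ with u pulled back from E is the sum of its values on the blocks. To reach a prescribed spin bordism class, add a suitable spin manifold with the constant map to E. This changes none of these numbers.

A family λ = (λ_i)_{i∈S} of surjections λ_i: V_i → ℤ is *admissible* if (λ_i⊗λ_j)(q_{ij}) = 0 for all distinct i, j ∈ S. It defines a V-structure with support S on X_λ = ∏_{i∈S} S². An element x ∈ V_i, for i ∈ S, goes to λ_i(x) times the generator of the i-th factor.

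For an independent set S, write X_S for the case where every λ_i is the first coordinate, and put x_S = ∏_{i∈S} x_{i1}.

In each case below we get a manifold M with H²(M) = V and a subgroup W ⊂ H³(M). Let R ⊂ H*(M) be the subring generated by V and W. For certain vertices i we will verify the following detection property.

> **(D_i)** Let p be a prime and z ∈ S²V. If ⟨zρ⟩ ≡ 0 mod p for all ρ ∈ R^{n−4}, then z_{ij} is a multiple of q_{ij} modulo p for every j ≠ i.

Applying it to z = x·x_{j1}, with j ≠ i, gives a consequence.

> **(D′_i)** If the V_i-component of x ∈ V is nonzero modulo p, then ⟨xρ⟩ ≢ 0 mod p for some ρ ∈ R^{n−2}.

### 4.1 Even dimensions

Let n = 2k with k ≥ 4. Take E = B and W = 0. Put S₀ = {8,10,…,2k+6}. Let Δ₁ and Δ₂ be the sets of even integers in [r/4, r/2] and [3r/4, r].

For each ordered pair (i,j) with i ∈ S₀ and j ≠ i, choose a set C_{ij} of k−2 vertices. Take it inside Δ₂ if j ≤ 5r/8, and inside Δ₁ otherwise. We choose all these sets distinct. This is possible because there are fewer than kr pairs, while the number of available sets grows at least quadratically in r. Neither i nor j lies in C_{ij} or is adjacent to it. Moreover,

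C_{ij} ⊂ {i′,j′} ∪ C_{i′j′} implies (i,j) = (i′,j′).  (4)

To see this, note first that i′ ∉ C_{ij}. If j′ were in C_{ij}, the remaining elements of C_{ij} would lie in C_{i′j′}. Then j′ and C_{i′j′} would lie in the same set Δ₁ or Δ₂, contrary to our choice. Hence C_{ij} = C_{i′j′}.

Framed bordism is rationally homology. So there is a closed framed 8-manifold P → B₁ with ⟨κ⟩ ≠ 0. By Lemma 5 we may assume that P is simply connected and H³(P) = 0.

Take the following blocks.

* **(E1)** The manifold X_{S₀}.
* **(E2)** For each (i,j) as above and each test pair (λ,λ′), a manifold defined as follows. Choose a monomial u = ∏_{c∈C_{ij}} x_{c,a(c)}, using different monomials for different test pairs. There are 3^{k−2} ≥ 9 choices. Take the product of k spheres defined by λ, λ′ and the coordinate functions dual to the factors of u.
* **(E3)** For each independent set {i} ⊔ C with |C| = k−4, the manifold P × X_C, where x_{ia} goes to x_a ∈ H²(P).

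Let M be given by Lemma 5. Then H²(M) = V, H³(M) = 0, and the kernel of S²V → H⁴(M) is I.

Every polynomial of degree k vanishes on the blocks (E3), since their supports have fewer than k elements. Comparing supports on the other blocks, and using (4) and §3, we find

⟨x_{S₀}⟩ = 1, ⟨zu⟩ = (λ⊗λ′)(z_{ij}), ⟨κ_i x_C⟩ ≠ 0.  (5)

The second formula holds for all z ∈ S²V and all data in (E2). The third holds for all data in (E3). By Lemma 2, (D_i) holds for every i ∈ S₀.

Put **θ = x_{S₀}**.

### 4.2 Odd dimensions

Let n = 2k+3 with k ≥ 2. An admissible family λ with k members defines a functional [λ]: SᵏV → ℤ by evaluation on X_λ. Let W ⊂ Hom(SᵏV,ℤ) be generated by these functionals. Choose a basis w₁, w₂, … of W. Represent each w_l by a disjoint union X_l of manifolds ±X_λ.

For n > 7 put Q = 0. For n = 7 let Q = 𝔽₃⁴ be Hamilton's quaternion algebra reduced modulo 3, with its standard bilinear form ( , ). Define endomorphisms Ω_x of Q, linear in x ∈ V, as follows. The map Ω_{x_{ia}} is multiplication by the a-th imaginary unit, on the left if i is odd and on the right if i is even. These maps are skew-symmetric. For fixed i they anticommute and have square −1.

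Let β be the integral Bockstein on mod 3 cohomology. Every alternating form on Q has the form ⟨βu·v⟩ for some closed framed 5-manifold L with a homomorphism Q → H²(L;𝔽₃). Indeed, consider (S³/ℤ₃) × T². Let s generate H¹(S³/ℤ₃;𝔽₃), and let e₁, e₂ be a basis of H¹(T²;𝔽₃). On the span of se₁ and se₂ the form ⟨βu·v⟩ is alternating and nonzero. Every alternating form is a sum of pullbacks of this one.

Take E = B × K(W*,3) × K(Q*,2), where Q* = Hom(Q,𝔽₃). Then H₃(E) = W* is free. Take the following blocks, sending all classes not mentioned to zero.

* **(O1)** For each l, the manifold X_l × S³, where w_l goes to the generator of H³(S³).
* **(O2)** For each independent set {i} ⊔ C with |C| = k−2, the manifold Y × X_C, where x_{i1}, x_{i2} go to the classes x, y of Lemma 4.
* **(O3)** If n > 7, the manifold (S³)³ × X_{C₀} for one independent set C₀ of size k−3, where w₁, w₂, w₃ go to the three generators of H³.
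* **(O4)** If n = 7, a manifold S² × L for each basis element x_{ia}. Here x_{ia} goes to the generator of H²(S²), and L realizes the form (Ω_{x_{ia}}u,v).

Lemma 5 gives a manifold M with

H²(M) = V, H³(M) = W ⊕ βQ, H²(M;𝔽₃) = V/3 ⊕ Q.

For w ∈ W, f ∈ SᵏV and (i,C) as in (O2), we have

⟨wf⟩ = w(f), ⟨m_i x_C⟩ = 1.  (6)

For n > 7 we also have

⟨w₁w₂w₃x_{C₀}⟩ = 1.  (7)

For n = 7 we have instead, for x ∈ V, w ∈ W and u, v ∈ Q,

⟨x·βu·v⟩ = (Ω_xu,v), ⟨xwv⟩ = 0.  (8)

Property (D_i) holds for every vertex i. To see this, extend a test pair (λ_i,λ_j) to an admissible family λ with k members, using first coordinates on a distant independent set C. Then ⟨z·x_C·[λ]⟩ = (λ_i⊗λ_j)(z_{ij}), and Lemma 2 applies. Since this holds for all i and all primes, the kernel of S²V → H⁴(M) is I.

Put **θ = m_i x_C** for one pair (i,C) as in (O2).

## 5. Self-equivalences

**Proposition 6.** *Every self-homotopy equivalence g of M has degree 1 and acts trivially on V and W. If n = 7, it preserves Q and acts on it by ±1.*

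*Proof.* By Lemma 1, g* acts on V_i by a sign ε_i. We use the following observation. If 1 ≤ d ≤ k and ∏_{i∈S} ε_i is the same for all independent d-element sets S, then all ε_i are equal. Indeed, any two vertices can be completed to independent sets by the same d−1 vertices.

*Case n = 2k.* By §3, g*κ_i = ε_iκ_i. The last formula in (5) gives ∏_{i∈S} ε_i = deg g for every independent set S of size k−3. So all ε_i equal one sign ε, and deg g = ε^{k−3}. The first formula in (5) gives deg g = εᵏ. Hence ε = deg g = 1.

*Case n = 2k+3 > 7.* By §3, g*m_i = m_i. The second formula in (6) shows that all ε_i equal one sign ε, and that deg g = ε^{k−2}. The first formula in (6) then gives (g*w)(f) = w(f) for all f. So g* is the identity on W = H³(M). Now (7) gives deg g = ε^{k−3}. Hence ε = deg g = 1.

*Case n = 7.* Since g*m_i = m_i and ⟨m_i⟩ = 1, the degree is 1. Let γ be the automorphism induced by g on the torsion subgroup βQ ≅ Q of H³(M). The number ⟨x·βu·v⟩ vanishes when v is the reduction of an integral class, so it depends only on x, βu and βv. Therefore (8) gives

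γᵀΩ_xγ = ε_iΩ_x for x ∈ V_i.

It follows that γ commutes with all the maps Ω_{x_{ia}}⁻¹Ω_{x_{ib}}. So it commutes with all left and all right multiplications of Q. It is therefore a scalar, γ = ±1. The displayed equation now gives ε_i = 1 for all i.

By (8) and (D′_i), the subspace Q consists exactly of those v ∈ H²(M;𝔽₃) with ⟨xhv⟩ = 0 for all x ∈ V and h ∈ W. It remains only to show that g* fixes W, since it will then preserve Q and act there by γ.

Let w = [λ]. By (6), g*w = w + βu for some u ∈ Q. Choose x = x_{i1} with i outside the support of λ. By (6) and (8), ⟨xwv⟩ = 0 for every v ∈ H²(M;𝔽₃). The same then holds for g*w. So Ω_xu = 0, and u = 0. ∎

## 6. Proof of Theorem A

The classes, numbers and properties established in §§4–5 are carried along by homotopy equivalences. So let M now be any closed topological manifold in one of these homotopy types. Suppose that G = ℤ/p acts effectively on M, where p is prime. By Proposition 6, G preserves the orientation and fixes V and W.

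We use the multiplicative spectral sequence

E₂^{a,b} = Hᵃ(G;Hᵇ(M)) ⟹ H_G^{a+b}(M).

Recall that H*(G;ℤ) = ℤ[t]/(pt), with t of degree two. Since H¹(M) = 0 and H³(G;ℤ) = 0, the restriction H_G²(M) → V is onto. Choose a linear section and extend it to a ring homomorphism z ↦ z̃ from the polynomial ring on V to H_G*(M).

### Step 1. The relations can fail only by multiples of t

For q ∈ I, the class q̃ restricts to zero on M. Let α(q) be its image in E_∞^{1,3} ⊂ H¹(G;H³(M)). We claim that α = 0.

By Proposition 6, the group H¹(G;H³(M)) vanishes unless n = 7 and p = 3. In that case G acts trivially on Q, and the group is Hom(G,βQ) ≅ Q.

No differential ends in the column a = 1. So every syzygy gives Σξ_sα(q_s) = 0 in H¹(G;H⁵(M)). Pairing with the invariant classes v ∈ Q and using (8), we get

Σ Ω_{ξ_s}α(q_s) = 0.  (9)

Fix x ∈ V_i, and write Ω_a = Ω_{x_{ia}} and ψ_a = α(xx_{ia}). Syzygy (2) gives Ω_aψ_b = Ω_bψ_a. For a ≠ b, multiplying by Ω_aΩ_b gives Ω_bψ_b = −Ω_aψ_a. There are three indices and the characteristic is odd, so all ψ_a vanish. Thus α(S²V_i) = 0.

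Applying (9) to syzygy (3) now gives Ω₁α(q_{ij}) = 0. This proves the claim.

Since E₂^{2,2} = tV, E₂^{3,1} = 0 and E₂^{4,0} is generated by t², we can write

q̃ = t·φ(q)~ + c(q)t²  (q ∈ I)  (10)

for some homomorphisms φ: I → V and c: I → ℤ. Here φ(q)~ is the chosen lift of φ(q).

### Step 2. The differential d₂ vanishes on R

It vanishes on V, so we need only treat W when n = 2k+3. Write d₂w = t·D(w), with D(w) ∈ V/p. For w, w′ ∈ W and f ∈ S^{k−1}V, the product ww′f has degree n+1 and is zero. The Leibniz rule and (6) give

w′(D(w)f) ≡ w(D(w′)f) mod p.

Let w = [λ], and suppose that x_{ia} occurs in D(w) with nonzero coefficient. Choose an independent set {i} ⊔ C with |C| = k−1 and C disjoint from the support of λ. Let w′ be given by the a-th coordinate on V_i and the first coordinates on C. For f = x_C the left side is nonzero and the right side is zero. This contradiction shows that d₂W = 0.

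### Step 3. The lifts can be corrected

Let i be a vertex occurring in θ, so that (D_i) holds. We show that there are lifts x̂_a ∈ H_G²(M) of x_a = x_{ia} with x̂_ax̂_b = 0 for all a, b.

Given a syzygy, put z = Σξ_sφ(q_s). Substitute (10) into Σξ̃_s q̃_s = 0. This shows that tz vanishes in E_∞^{2,4}. Only d₂ can end at that position, so tz = d₂y for some y ∈ H⁵(M)^G.

For ρ ∈ R^{n−4} we have yρ ∈ H^{n+1}(M) = 0. By Step 2,

t·zρ = d₂(yρ) = 0 in H²(G;Hⁿ(M)) = ℤ/p.

So ⟨zρ⟩ ≡ 0 mod p. By (D_i), the hypothesis of Lemma 3 holds for φ modulo p.

With v as in that lemma, put x̂_a = x̃_a − v(x_a)t. Then (10) becomes

x̂_ax̂_b = c_{ab}t²

for some integers c_{ab}. If t² = 0 in H_G⁴(M), we are done.

Otherwise d₄: E₄^{0,3} → E₄^{4,0} is zero. The differential d₃ on E₃^{0,3} has zero target. Together with Step 2, this shows that every element of W, and hence of R, lifts to H_G*(M).

Choose e ≠ a. The identity x̂_e(x̂_ax̂_b) = x̂_a(x̂_ex̂_b) gives

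t²(c_{ab}x̂_e − c_{eb}x̂_a) = 0.

Multiply by a lift of any ρ ∈ R^{n−2}. No differential ends in the top row of the spectral sequence, so ⟨(c_{ab}x_e − c_{eb}x_a)ρ⟩ ≡ 0 mod p. By (D′_i), c_{ab} ≡ 0 mod p. Hence x̂_ax̂_b = 0.

### Step 4. The prime p divides ⟨θ⟩

Let Σ be an odd-dimensional sphere of dimension greater than n+1, with a free linear G-action. Put Λ = Σ/G and M_G = (M×Σ)/G, and restrict all equivariant classes to this compact space.

By Step 3, we can form θ from the corrected lifts, including its factor m_i when n is odd. This gives a class θ̂ ∈ Hⁿ(M_G) that restricts to θ on M.

Let F be the fixed set, which may be empty. The Künneth formula gives

H²(F×Λ) = H²(F) ⊕ H⁰(F;ℤ/p)t.

On {point}×Λ, a corrected lift x̂ restricts to some multiple bt. Since x̂² = 0, we have b²t² = 0, so b ≡ 0 mod p. Thus on F×Λ every corrected lift is pulled back from F. By naturality, the restriction of θ̂ to F×Λ is pulled back from Hⁿ(F).

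The action is effective, so F is a proper closed subset of the connected manifold M. Duality gives Hⁿ(F) ≅ H₀(M, M∖F) = 0. Hence θ̂ vanishes on F×Λ and comes from

Hⁿ(M_G, F×Λ) ≅ H_cⁿ((M∖F)/G).

This isomorphism holds because ((M∖F)×Σ)/G is a Σ-bundle over (M∖F)/G.

Consequently θ lies in the image of

H_cⁿ((M∖F)/G) → H_cⁿ(M∖F) → Hⁿ(M).

The first map is induced by a p-sheeted covering of oriented manifolds. So p divides ⟨θ⟩. But ⟨θ⟩ = 1 by (5) and (6).

This contradiction shows that M is asymmetric. Since b₂(M) = 3r, varying r gives infinitely many homotopy types. Theorem A is proved. ∎

## 7. Proof of Theorem B

Let τ be an involution with fixed set F. The *double* of a singular disc D with boundary in F is the homology class [D − τD].

**Lemma 7.** *Let τ be a smooth involution on a manifold U of dimension n ∈ {5,6}, with fixed set F of codimension three. Let a be the double of a disc whose boundary is an embedded circle in F. If w₂(a) = 0, one can do equivariant surgery on an embedded 2-sphere representing a. The fixed set changes by surgery on a circle.*

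*Proof.* Arrange that the disc leaves F along a nowhere zero normal vector field. By general position, its interior misses F and embeds in (U∖F)/τ. Its double is then a smooth invariant sphere on which τ is a reflection.

Trivialize the normal bundle over one hemisphere. The equivariant bundle is determined by the loop of (−1)-eigenspaces along the equator. This loop lies in the Grassmannian of 2-planes in ℝ^{n−2}, whose fundamental group is ℤ/2. The two possibilities are the product bundle, and O(1) with complex conjugation plus a product bundle. The second has w₂ ≠ 0.

So the sphere has an equivariant neighbourhood S²×D^{n−2} with a linear action. This action extends over D³×S^{n−3}. ∎

### 7.1 Dimension five

A closed simply connected 5-manifold is smoothable, since H⁴(–;ℤ/2) vanishes. We use Barden's classification [Ba]. Such a manifold is determined by H₂ and w₂. The torsion of H₂ has the form A⊕A or A⊕A⊕ℤ/2. The manifold is a connected sum of pieces of the following types:

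* S⁵, SU(3)/SO(3), and the two S³-bundles over S²;
* spin manifolds with H₂ = (ℤ/l)²;
* non-spin manifolds with H₂ = (ℤ/l)², where l is a power of two.

It suffices to give each piece an involution with a two-dimensional fixed component. We can then form the connected sum equivariantly.

On S⁵ use a linear involution. Regard SU(3)/SO(3) as the space of symmetric matrices in SU(3). Complex conjugation then has ℝP² as a fixed component. The two bundles are N_d = S(O(d)⊕O) → ℂP¹ for d = 0,1, and complex conjugation on N_d fixes a surface.

Every class in H₂(N_d) = ℤ is a double as in Lemma 7. To see this, start with half of an invariant section, or with a small disc in the fixed set. Adding a spherical class to the disc changes its double by twice that class.

If dl is even, we can therefore do equivariant surgery on l times the generator. The sphere meets a generator of H₃ algebraically l times, so its meridian has order l in the complement. The resulting simply connected manifold N thus has an exact sequence

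0 → ℤ/l → H₂(N) → ℤ/l → 0.

So H₂(N) has order l² and is generated by two elements. By Barden's description it is (ℤ/l)². Finally, N is spin exactly when d = 0. This gives all remaining pieces.

### 7.2 Surgery in dimension six

We first record a smoothing fact. Let N be a closed topological 6-manifold and let T ⊂ N be a locally flat disjoint union of copies of S²×D⁴, possibly empty.

> **(S)** There is an open neighbourhood N° of T such that N° → N is 3-connected and the smooth structure of T extends to N°.

Indeed, N has a handle decomposition relative to T. Take an open collar neighbourhood of the union of T and the handles of index at most three. The smoothing extends because Top/O is 2-connected [KS].

Call a closed simply connected 6-manifold N *real* if it has an involution τ and an invariant simply connected open set U such that:

1. U has a smooth structure for which τ is smooth;
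2. F = U^τ is a nonempty connected 3-manifold;
3. the doubling map H₂(U,F) → H₂(N), c ↦ c − τc, is onto.

Such an involution reverses orientation. By the relative Hurewicz theorem, every class in H₂(N) is then the double of a disc.

We will show that every closed simply connected 6-manifold is real. For smooth manifolds the whole argument takes place in the smooth category, with U = N.

**Lemma 8.** *Real manifolds are closed under connected sum, with either orientation, and under surgery on an embedded S²×D⁴.*

*Proof.* Form connected sums at points of F. Either orientation is possible, because the local representation has an orientation-reversing automorphism.

Next, the result of a surgery on S²×D⁴ depends only on the homology class a of the core. Given two such embeddings, make them disjoint by general position and apply (S). Homologous 2-spheres in a simply connected smooth 6-manifold are isotopic, and π₂(SO(4)) = 0. So the two results agree.

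Since w₂(a) = 0, we may therefore use the equivariant surgery of Lemma 7. The boundary circle can be embedded because dim F = 3. The new open set is simply connected and its fixed set is connected. Every class in the new H₂ comes from the complement of the sphere. By general position it is the double of a disc missing the sphere. ∎

**Reduction to torsion-free homology.** Suppose a ∈ H₃(M) is a nonzero torsion class. The Hurewicz map in degree three is onto. So (S) and Whitney's theorem represent a by an embedded sphere, and its normal bundle is trivial because π₂(SO(3)) = 0.

Let M₁ be the result of surgery on this sphere. Up to homotopy, the trace is obtained from M by attaching a 4-cell and from M₁ by attaching a 3-cell. Hence M₁ is simply connected and H₃(M₁) injects into H₃(M)/ℤa. Its torsion is therefore smaller than that of H₃(M).

We recover M from M₁ by surgery on a 2-sphere. By induction and Lemma 8, we may assume that H₃(M) is torsion-free. By duality, all homology of M is then torsion-free.

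### 7.3 The torsion-free case

We use the classification of Wall [Wa] and Jupp [Ju]. A closed oriented simply connected topological 6-manifold with torsion-free homology is determined by the following invariants:

* the even number b₃, the group H = H², and the class w = w₂ ∈ H/2;
* the cubic form μ, the Pontryagin functional p₁: H → ℤ, and the Kirby–Siebenmann functional ks: H → ℤ/2.

A system of invariants is realized exactly when

μ(c,c,c) ≡ p₁(c) + 24 ks(c) mod 48 for all lifts c ∈ H of w.  (11)

The manifold is smoothable exactly when ks = 0. In that case the invariants determine its diffeomorphism type.

Fix (H,w). The triples (μ,p₁,ks) satisfying (11) form an abelian group 𝒥. A *model* is an oriented real manifold N with torsion-free homology and b₃ = 0, together with a homomorphism H → H²(N) sending w to w₂(N). Pulling back its invariants gives an element of 𝒥.

Products of complex projective spaces of total complex dimension three are real under complex conjugation. So is the flag manifold U(3)/T³.

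**Lemma 9.** *Models generate 𝒥. Smooth models generate the subgroup where ks = 0.*

*Proof. Case ks = 0 and w = 0.* Condition (11) says p₁(x) ≡ 4μ(x,x,x) mod 24. This implies μ(x,x,y) ≡ μ(x,y,y) mod 2.

Each λ: H → ℤ = H²(ℂP³) gives a model with invariants A(λ) = (λ³,4λ,0). Let λ_i be coordinates on H. Subtract multiples of A(λ_i+λ_j+λ_l), then of A(λ_i±λ_j), and then of A(λ_i). By the parity condition, this reduces us to μ = 0. Then p₁ is divisible by 24, and 8A(λ) − A(2λ) = (0,24λ,0) finishes this case.

*Case ks = 0 and w ≠ 0.* Realize the triple by a smooth manifold. Choose a basis c, e₂, …, e_b of H with c a lift of w. The manifold has a stable complex structure with c₁ = c, because π_j(SO/U) = 0 for j = 3,4,5. Together with e₂, …, e_b it defines a class in Ω₆^U((ℂP^∞)^{b−1}).

This group is generated by products of projective spaces and the Milnor hypersurface H_{2,2} = U(3)/T³ [St]. Each generator is a model, with c sent to its first Chern class. The invariants μ and p₁ are characteristic numbers, so the claim follows.

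*General case.* It remains to realize every functional ks by a model. We construct real manifolds E₀ and E₁, with torsion-free homology and b₃ = 0, and classes y ∈ H²(E_j) such that

w₂(E_j) = jy mod 2 and ks(y) = 1.

This suffices. Given ks, lift it to λ: H → ℤ, take j = ks(w), and use the homomorphism x ↦ λ(x)y.

Let X be the minimal resolution of the surface z₁² + z₂³ + z₃⁵ = 0 in ℂ³. It is the interior of the E₈ plumbing. Its one-point compactification Z is obtained from Freedman's E₈-manifold [Fr] by collapsing a compact contractible 4-manifold.

By the double suspension theorem [Ca], Z×ℝ² is a manifold. By the cell-like approximation theorem [Si], it is homeomorphic to the product of the E₈-manifold with ℝ². So its Kirby–Siebenmann class is nonzero on [Z].

The circle acts on X and Z with weights (15,10,6). Using the j-th power of this action, form the bundles

U_j = S³ ×_{S¹} X ⊂ E_j = S³ ×_{S¹} Z

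over ℂP¹. Let y be pulled back from the generator of H²(ℂP¹). Then E_j is a closed simply connected 6-manifold whose homology is free and lies in even degrees. Also H₂(U_j) = H₂(E_j). The class y is dual to a fibre, so ks(y) = 1.

The residue form trivializes the canonical bundle of X, and the circle acts on it with weight 15+10+6−30 = 1. Hence w₂(E_j) = jy mod 2.

Complex conjugation on S³ and X gives an involution of E_j that is smooth on U_j. The E₈ diagram has no symmetry, so conjugation preserves each exceptional curve and fixes their intersection points. The real points of these curves therefore form a connected union of circles. Positive real scaling joins every real point of X to this union. The fixed set in U_j is a bundle over ℝP¹ with fibre X(ℝ), so it is a connected 3-manifold.

Finally, H₂(E_j) is generated by the exceptional curves in a real fibre, together with the section defined by one of their intersection points. All these spheres are doubles. So E_j is real. ∎

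Now let M have torsion-free homology. By Lemma 9, some connected sum N of models, with suitable orientations, gives the same element of 𝒥 as M.

We may assume that the dual map H₂(N) → H* is onto, by adding pairs of oppositely oriented models. If w = 0, use ℂP³ with each coordinate function. If w ≠ 0, use ℂP¹×ℂP², whose first Chern class is primitive, with all e_i sent to zero. Also use one ℂP³ for each e_i, sending that class to the generator and the other e_l to zero.

The class w₂(N) comes from w, so it vanishes on the kernel of H₂(N) → H*. Do surgery on 2-spheres representing a basis of this kernel. By Lemma 8, the result N′ is real.

It has H₂(N′) = H*, so its homology is torsion-free. Each surgery lowers the Euler characteristic by two, so b₃(N′) = 0. The classes in H extend over the trace of the surgeries. Hence N′ has the same w, μ, p₁ and ks as M.

The manifold S³×S³ is real under interchange of its factors. By the classification, M is homeomorphic to the connected sum of N′ with b₃(M)/2 copies of S³×S³. If M is smooth, it is diffeomorphic to this sum. So M is real, and Theorem B is proved. ∎
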